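\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Oseen}{\mathcal{O}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\IQ}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ppp}{\mathfrak{p}}
\newcommand{\qqq}{\mathfrak{q}}
\newcommand{\ddd}{\mathfrak{d}}
\newcommand{\vt}{\mathbf{t}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[$\ell$-torsion in algebraic families]{The $\ell$-torsion in class groups in arbitrary algebraic families of number fields}
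\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We bound the average and the higher moments of the $\ell$-torsion $\Cl_K[\ell]$, as $K$ runs through the fields obtained by specialising the parameters of an arbitrary absolutely irreducible polynomial. There is no restriction on the degree, the Galois group or the density of the family. On average we save a power of the discriminant of order $\ell^{-2/3}$, whereas the bound that Ellenberg and Venkatesh derived from the Riemann hypothesis saves a power of order $\ell^{-1}$. The results are unconditional, and they allow $\ell$ to grow with the height of the parameters. The proof shows, by a $p$-adic determinant method, that few members of a family can share a given relation between small prime ideals. We give applications to cyclic fields of every prime degree, ordered by discriminant, and to exponents of class groups.
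\end{abstract}

\maketitle

\section{Introduction}

Let $\ell\in\IN=\{1,2,3,\ldots\}$. We study the size of the $\ell$-torsion subgroup $\Cl_K[\ell]$ of the class group of a number field $K$ that varies in an algebraic family. We write $D_K$ for the absolute value of the discriminant of $K$ and $R_K$ for its regulator. Subscripts on $\ll$ and $O$ list the quantities on which the implied constant may depend, and $H\geq 3$ throughout.

Let $F\in\IZ[t_1,\ldots,t_s,x]$ be irreducible over $\Qbar$, of degree $d\geq 2$ in $x$. Denote by $S_F(H)$ the set of $\vt\in\IZ^s\cap[-H,H]^s$ for which $F(\vt,x)$ is irreducible of degree $d$ over $\IQ$, and put $K_\vt=\IQ[x]/(F(\vt,x))$. Our main result holds for every such family.

\begin{theorem}\label{thm:main}
There is $c=c(F)>0$ such that, for all real $k\geq 1$ and all $\ell\in\IN$ with $\ell\leq(\log H)^{3/8}$,
$$\sum_{\vt\in S_F(H)}\left(\frac{\#\Cl_{K_\vt}[\ell]}{D_{K_\vt}^{1/2}}\right)^{k}\ll_{F,k}H^{s-c\min\{1,\,k/\ell\}^{2/3}}.$$
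\end{theorem}

The case $k=1$ gives a bound for almost every member of the family.

\begin{corollary}\label{cor:almostall}
There is $c=c(F)>0$ with the following property. If $\ell\leq(\log H)^{3/8}$, then all but $O_F(H^{s-c\ell^{-2/3}})$ of the $\vt\in S_F(H)$ satisfy
$$\#\Cl_{K_\vt}[\ell]\leq D_{K_\vt}^{\frac12-c\ell^{-2/3}}.$$
\end{corollary}

For instance, $F=t_0x^d+\cdots+t_d$ gives all number fields of degree $d$, ordered by the height of a defining polynomial. One may equally take $F$ to define a regular Galois extension of $\IQ(t)$ with any group for which one exists, such as an abelian, dihedral or alternating group. The family may also be very thin, as it is for $F=x^2-f(t)$ with $f$ squarefree of large degree.

\subsection{Background}
For a field $K$ of degree $d\geq 2$, Landau's estimate (see \cite{Lou}) reads
\begin{equation}\label{eq:landau}
\#\Cl_K\cdot R_K\ll_d D_K^{1/2}(\log D_K)^{d-1}.
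\end{equation}
As $R_K\gg_d1$, each term in Theorem \ref{thm:main} is trivially at most a power of $\log H$. It is conjectured that
\begin{equation}\label{eq:conj}
\#\Cl_K[\ell]\ll_{d,\ell,\varepsilon}D_K^{\varepsilon}.
\end{equation}
Under the generalised Riemann hypothesis, Ellenberg and Venkatesh \cite{EV} used small split primes to obtain
\begin{equation}\label{eq:EV}
\#\Cl_K[\ell]\ll_{d,\ell,\varepsilon}D_K^{\frac12-\frac{1}{2\ell(d-1)}+\varepsilon}.
\end{equation}
This was later proved unconditionally for almost all fields in many families, see for example \cite{EPW,FW1,PTW}. Frei, Sofos and Widmer \cite{FSW} have recently brought the quasi-Riemann hypothesis to bear on the problem. For $\ell=2$ and $\ell=3$ there are stronger pointwise results, which rest on special features of these primes \cite{BSTTTZ,EV,CK}.

Frei and Widmer \cite{FW2} went beyond \eqref{eq:EV} on average. They observed that large $\ell$-torsion forces a relation
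\begin{equation}\label{eq:relation}
\alpha\Oseen_K=(\ppp\qqq^{-1})^{\ell}
\end{equation}
between two small prime ideals, with $\alpha$ of small height, and they counted the possible minimal polynomials of $\alpha$. For the average over quadratic fields this saves $1/(\ell+2)$ in the exponent. Koymans and Thorner \cite{KT} improved the saving to $1/(\ell+1)$. For primes $\ell\geq5$ the saving $3/(2\ell+2)$ is due to Heath-Brown and Pierce \cite{HBP} in the imaginary case and to Chan and Koymans \cite{CK} in the real case. All these savings are $O(1/\ell)$, because counting minimal polynomials gives nothing once there are more polynomials than fields. For the same reason the approach weakens as the family gets thinner.

We keep the relation \eqref{eq:relation} and, as in \cite{KT}, fix the rational primes $p$ and $q$ below $\ppp$ and $\qqq$. The new step is Proposition \ref{prop:count}: if $p^\ell,q^\ell\leq H^u$, then the proportion of the family in which such a relation holds is $O(H^{-c/u^2})$. This is a power saving for arbitrarily large $u$. For primes up to $H^\theta$ we have $u=\ell\theta$, and there are at most $H^{2\theta}$ pairs $p,q$. Balancing $\theta$ against $(\ell\theta)^{-2}$ leads to $\theta\asymp\ell^{-2/3}$.

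The proof uses the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic form of Heath-Brown \cite{HB}. The closest earlier work is that of Diao \cite{Diao}. Refining an argument of Reuss \cite{Reuss}, Diao showed that the Pell equation with $D\leq X$ has a non-trivial solution of size at most $D^u$ for only $O(X^{1-c/u^2})$ values of $D$. That argument starts from a factorisation of the Pell equation. In a general family there is no such equation, and we use instead that two conjugates of $\alpha$ are congruent modulo ramified primes. As in \cite{Diao}, only one of the degrees of the auxiliary polynomial grows with $u$.

Our results fall well short of \eqref{eq:conj}: they are not pointwise, and the saving still tends to $0$ with $1/\ell$. We should also mention that a proof of Vojta's conjecture has very recently been announced \cite{OAI}. We have not examined it and make no use of it. We expect Vojta's conjecture to imply \eqref{eq:conj} for each fixed $\ell$, which would supersede our bounds except for their uniformity in $\ell$.

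\subsection{Further main results}
Families ordered by discriminant can be treated when they admit a parametrisation. We carry this out for cyclic fields of prime degree $d$. There are $\asymp X^{1/(d-1)}$ of these with $D_K\leq X$.

\begin{theorem}\label{thm:cyclic}
For each prime $d$ there is $c=c(d)>0$ with the following property. Let $k\geq 1$, $\ell\in\IN$ and $X\geq 2$. The sum over all cyclic fields $K$ of degree $d$ with $D_K\leq X$ satisfies
$$\sum_K\#\Cl_K[\ell]^k\ll_{d,\ell,k}X^{\frac k2+\frac1{d-1}-c\min\{1,\,k/\ell\}^{2/3}}.$$
\end{theorem}

If $\ell/k$ is large in terms of $d$, this improves \cite[Theorems 1.1 and 1.5]{FW2}, which concern $d=2$ and $d=3$, as well as the bounds for these families that follow from \cite{FW1,PTW,KT}.

Both theorems are deduced from a statement about one-parameter families which is uniform in the defining polynomial. Let $A\geq2$. We call $F\in\IZ[z,x]$ \emph{$(A,H)$-admissible} if it is monic of degree at least $2$ in $x$, irreducible over $\Qbar$, of total degree at most $A$, and if its coefficients are at most $H^A$ in absolute value.

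\begin{theorem}\label{thm:pencil}
There is $c=c(A)>0$ such that, for all $(A,H)$-admissible $F$, all $k\geq1$ and all $\ell\leq(\log H)^{3/8}$,
$$\sum_{z\in S_F(H)}\left(\frac{\#\Cl_{K_z}[\ell]}{D_{K_z}^{1/2}}\right)^{k}\ll_{A,k}H^{1-c\min\{1,\,k/\ell\}^{2/3}}.$$
\end{theorem}

This includes short intervals. The choice $F=x^2-(X+z)$ with $X\in\IN$ and $H=X^\eta$ gives a saving of order $\ell^{-2/3}$ for the quadratic fields $\IQ(\sqrt{D})$ with $|D-X|\leq X^\eta$, for every fixed $\eta>0$.

\subsection{Further results}
The method still gives a saving when $\ell$ is somewhat larger than $\log H$. This has a consequence for exponents of class groups.

\begin{theorem}\label{thm:exponent}
Let $F$ be as in Theorem \ref{thm:main} and let $0<\varepsilon<1/2$. For all but $o(H^s)$ of the $\vt\in S_F(H)$, either the exponent of $\Cl_{K_\vt}$ exceeds $(\log H)^{9/8-\varepsilon}$, or $R_{K_\vt}\geq\exp(\frac12(\log H)^\varepsilon)$.
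\end{theorem}

The second alternative does not occur for imaginary quadratic fields. So in any polynomial family of such fields, almost all exponents are larger, by a power of $\log D_K$, than the lower bound of order $\log D_K/\log\log D_K$ that Boyd and Kisilevsky \cite{BK} derived from the Riemann hypothesis.

\subsection{Plan of the paper}
The relation \eqref{eq:relation} is derived in \S\ref{sec:key}. In \S\ref{sec:framework} we reduce the problem to two counting questions. The main one, on fields that share a relation, is answered in \S\ref{sec:counting}. The other one concerns fields with small discriminant or too few small primes, and is answered in \S\ref{sec:bad}. We put these results together in \S\ref{sec:proofs}, and treat cyclic fields in \S\ref{sec:cyclic}.

\section{The key lemma}\label{sec:key}

For a number field $K$ of degree $d\geq2$ we put
$$I_\ell(K)=\frac{\#\Cl_K\cdot R_K}{\#\Cl_K[\ell]}.$$
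Then $I_\ell(K)\gg_d1$, and \eqref{eq:landau} becomes
\begin{equation}\label{eq:I}
\frac{\#\Cl_K[\ell]}{D_K^{1/2}}\ll_d\frac{(\log D_K)^{d-1}}{I_\ell(K)}.
\end{equation}
We call $\alpha\in K^\times$ \emph{balanced} if $|\sigma(\alpha)|\leq 2|\sigma'(\alpha)|$ for all embeddings $\sigma,\sigma':K\to\IC$. The following lemma is the pigeonhole argument of \cite[Lemma 2.3]{EV} and \cite[Proposition 2.1]{FW2}, in the form that we need.

\begin{lemma}\label{lem:key}
There is a constant $C_d$ such that any set of more than $C_dI_\ell(K)$ prime ideals of $\Oseen_K$ contains $\ppp\neq\qqq$ for which $(\ppp\qqq^{-1})^\ell$ has a balanced generator.
\end{lemma}

\begin{proof}
More than $C_dR_K$ of the prime ideals, say $\ppp_1,\ppp_2,\ldots$, have their classes in a single coset of $\Cl_K[\ell]$. Choose generators $\alpha_i$ of $(\ppp_i\ppp_1^{-1})^\ell$. Let $r$ be the unit rank, and map $K^\times$ to $V=\IR^{r+1}/\IR(1,\ldots,1)$ by $\alpha\mapsto(\log|\alpha|_v)_{v\mid\infty}$. The image of $\Oseen_K^\times$ is a lattice $\Lambda$ of covolume $\asymp_dR_K$. By Northcott's theorem its non-zero vectors have length $\gg_d1$, so balls of a small radius depending only on $d$ embed into $V/\Lambda$. If $C_d$ is large enough, two of the balls centred at the images of the $\alpha_i$ meet. Then some $\alpha_i/\alpha_j$ with $i\neq j$ becomes balanced after multiplication by a unit.
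\end{proof}

\section{Framework}\label{sec:framework}

In this section and the next two, $F$ is an $(A,H)$-admissible polynomial of degree $d$ in $x$, and $\Delta\in\IZ[z]$ is its discriminant with respect to $x$. All implied constants may depend on $A$, but not on $\ell$, and we assume that $H$ is large in terms of $A$. For $z\in S_F(H)$ we have $D_{K_z}\mid\Delta(z)$, and hence $\log D_{K_z}\ll\log H$. We put
$$\gamma=1/(A+2).$$

We call a prime $p$ \emph{suitable} for $z\in S_F(H)$ if $F$ is irreducible in $\IF_p[z,x]$, if $p\nmid\Delta(z)$, and if $F(z,x)$ has a root modulo $p$. In this case $p$ is unramified in $K_z$, and the prime ideals of degree one above $p$ are the ideals $(p,x-\rho)$, where $\rho$ runs through these roots.

Let $\B(Z,M)$ be the set of $z\in S_F(H)$ such that $D_{K_z}<H^\gamma$ or at most $M$ primes $p\leq Z$ are suitable for $z$. For distinct primes $p$ and $q$, let $S_\ell(p,q)$ be the set of $z\in S_F(H)$ such that
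\begin{enumerate}
\item $D_{K_z}\geq H^\gamma$,
\item both $p$ and $q$ are suitable for $z$,
\item there are prime ideals $\ppp\mid p$ and $\qqq\mid q$ of degree one in $K_z$ for which $(\ppp\qqq^{-1})^\ell$ has a balanced generator.
\end{enumerate}

\begin{proposition}\label{prop:framework}
For all $Z\geq2$ and $M>0$ we have
$$\#\{z\in S_F(H)\,;\ I_\ell(K_z)\leq M/C_d\}\leq\#\B(Z,M)+Z^2\max_{\substack{p,q\leq Z\\ p\neq q}}\#S_\ell(p,q).$$
\end{proposition}

\begin{proof}
Suppose that $z$ is counted on the left and is not in $\B(Z,M)$. Choose one prime ideal of degree one above each suitable prime $p\leq Z$. Lemma \ref{lem:key}, applied to this set, shows that $z$ lies in one of the sets $S_\ell(p,q)$.
\end{proof}

\section{Counting fields that share a relation}\label{sec:counting}

This section is devoted to the following result.

\begin{proposition}\label{prop:count}
There is $c_0=c_0(A)>0$ with the following property. Let $0<\theta\leq1/4$ and $\ell\in\IN$, and suppose that $u=\max\{1,\ell\theta\}$ satisfies $u\leq(\log H)^{1/8}$. Then, for all distinct primes $p,q\leq H^\theta$,
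$$\#S_\ell(p,q)\ll H^{1-c_0/u^2}.$$
\end{proposition}

\subsection{Two lemmas}
We use Walkowiak's quantitative form \cite{Wal} of Hilbert's irreducibility theorem. It matters to us that the coefficients enter only logarithmically.

\begin{lemma}[Walkowiak]\label{lem:HIT}
Let $\Theta\in\IZ[n,T]$ be irreducible over $\IQ$, of degree $h\geq1$ in $T$ and at most $\delta$ in $n$, with coefficients at most $B$ in absolute value. Here $\delta\geq 1$, $B\geq16$, and $L\geq3$. The number of integers $|n|\leq L$ for which $\Theta(n,T)$ fails to be irreducible of degree $h$ over $\IQ$ is
$$\ll_h(\delta\log B\log L)^{O(1)}L^{1/2},$$
with an absolute exponent.
\end{lemma}

\begin{lemma}\label{lem:Sunit}
Let $f\in\IZ[n]$ be non-constant of degree at most $\delta$, let $\mathscr{P}$ be a set of at most $P$ primes, where $P\geq1$, and let $0<\eta\leq1/2$ and $L\geq1$. The number of integers $0\leq n\leq L$ for which $f(n)$ is non-zero and has all its prime factors in $\mathscr{P}$ is
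$$\ll\delta P\exp\left(O(\delta P^\eta/\eta)\right)L^{1-\eta/2}.$$
\end{lemma}

\begin{proof}
For $r\in\mathscr{P}$ and $a\geq1$, call the class of $n$ modulo $r^a$ \emph{active} if $v_r(n-\rho)>a-1$ for some root $\rho\in\Qbar_r$ of $f$. There are at most $\delta$ active classes modulo $r^a$. Given $n$ with $f(n)\neq0$, let $a_r(n)$ be the largest $a$ for which $n$ is active modulo $r^a$, or $0$ if there is none. Then $v_r(n-\rho)\leq a_r(n)$ for all roots $\rho$. Consequently all $v_r(n-\rho)$, and hence $v_r(f(n))$, are determined by $a_r(n)$ and the class of $n$ modulo $r^{a_r(n)}$.

Put $m(n)=\prod_{r\in\mathscr{P}}r^{a_r(n)}$. For the integers $n$ to be counted, $|f(n)|$ is determined by $m(n)$ and the class of $n$ modulo $m(n)$. Moreover, the $n$ with $m\mid m(n)$ lie in at most $\delta^{\omega(m)}$ classes modulo $m$. Summing over the $m$ composed of primes in $\mathscr{P}$, we have
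$$\Sigma:=\sum_m\delta^{\omega(m)}m^{\eta-1}=\prod_{r\in\mathscr{P}}\left(1+\frac{\delta}{r^{1-\eta}-1}\right)\leq\exp\left(O(\delta P^\eta/\eta)\right).$$
At most $2\delta\Sigma L^{1/2}$ of our integers have $m(n)\leq L^{1/2}$, since $|f|$ takes each value at most $2\delta$ times. For $O(\delta PL^{1/2})$ of them, $m(n)$ has a prime factor larger than $L^{1/2}$. For all others, $m(n)$ has a divisor $m\in(L^{1/2},L]$, so their number is
$$\ll\sum_{L^{1/2}<m\leq L}\delta^{\omega(m)}\frac Lm\leq\Sigma L^{1-\eta/2}.$$
\end{proof}

\subsection{A quotient of two conjugates}
Let $z\in S_\ell(p,q)$, and fix $\ppp$, $\qqq$ and a balanced generator $\alpha$ as in the definition of this set. For a root $x$ of $F(z,\cdot)$ and $\xi\in K_z$, we write $\xi(x)$ for the corresponding conjugate of $\xi$.

Let $r$ be a prime dividing $D_{K_z}$. A non-trivial element of an inertia group above $r$ sends some root $x$ to a root $x'\neq x$. Hence there is a prime ideal of $\IQ(x,x')$ above $r$ that contains $\xi(x)-\xi(x')$ for all $\xi\in\Oseen_{K_z}$. The product of all these primes $r$ is $\gg D_{K_z}^{1/d}\geq H^{\gamma/d}$, and there are fewer than $d^2$ pairs of roots. So we can fix one pair $x_z\neq x_z'$ and a squarefree ideal $\ddd_z$ of $M_z=\IQ(x_z,x_z')$ such that $\ddd_z$ contains $D_{K_z}$ and all the differences $\xi(x_z)-\xi(x'_z)$, and
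\begin{equation}\label{eq:gain}
N(\ddd_z)^{1/[M_z:\IQ]}\geq H^{\gamma'},\qquad\text{where }\gamma'=\gamma/A^6.
\end{equation}
Note that $\ddd_z$ is coprime to $pq$. We put
$$\tau_z=\alpha(x_z)/\alpha(x_z')\in M_z.$$
All conjugates of $\tau_z$ have absolute value at most $2$. The number $(pq)^\ell\tau_z$ is an algebraic integer, and $\tau_z$ is a unit at all primes not dividing $pq$. Since $q^\ell\alpha\in\Oseen_{K_z}$, we have
\begin{equation}\label{eq:congruence}
\Delta(z)\equiv0\quad\text{and}\quad\tau_z\equiv1\pmod{\ddd_z}.
\end{equation}

Choose $A_1=A_1(A)$ such that $|\Delta(z)|\leq H^{A_1}$ and $|x+\lambda x'|^{A^2}\leq H^{A_1}$ whenever $|z|\leq H$, $0\leq\lambda\leq A^4$ and $x,x'$ are complex roots of $F(z,\cdot)$. We set
\begin{gather*}
\nu=\lceil(2A_1+2)/\gamma'\rceil,\qquad J=\nu^2,\qquad\mu=\lceil8J^2u^2\rceil,\\
L=H^{1/(2\mu)},\qquad e=\lfloor1/(4\theta)\rfloor,\qquad Q=(pq)^e.
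\end{gather*}
Thus $\nu$ and $J$ depend only on $A$, and
\begin{equation}\label{eq:sizes}
e\geq\frac1{8\theta},\qquad QL\leq H,\qquad\mu\ll(\log H)^{1/4},\qquad\log L\gg(\log H)^{3/4}.
\end{equation}

The algebra $\IQ[z,1/\Delta][x,x']/(F(z,x),F(z,x'))$ is \'etale over $\IQ[z,1/\Delta]$. Its spectrum is therefore a disjoint union of at most $d^2$ smooth curves, each irreducible over $\IQ$. The point $P_z=(z,x_z,x_z')$ lies on one of them, which is not the diagonal.

We partition $S_\ell(p,q)$ into $O(H/L)$ sets $\W$ with the following properties.
\begin{enumerate}
\item All $z\in\W$ have the form $z=z_0+Qn$ with $0\leq n\leq L$, for a fixed $z_0\in\W$.
\item All the points $P_z$ with $z\in\W$ lie on the same curve $Y$.
\item The root of $F(z_0,\cdot)$ modulo $p$ that defines $\ppp$ is the same for all $z\in\W$, and likewise for $\qqq$.
\end{enumerate}
To prove Proposition \ref{prop:count}, it suffices to show that
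\begin{equation}\label{eq:goal}
\#\W\ll L^{1-c}
\end{equation}
for some $c=c(A)>0$. From now on $\W$ is fixed, and we regard $n=(z-z_0)/Q$ also as a coordinate on the line. Let $\M=\IQ(z,x,x')$ be the function field of $Y$, and let $N$ be its degree over $\IQ(z)$. We choose a generator $w=x+\lambda x'$ of $\M$ over $\IQ(z)$, with an integer $0\leq\lambda\leq A^4$, and write $w_z=w(P_z)$.

Next we describe $\tau_z$ at the prime $p$. Let $\Oseen_p$ be the valuation ring of $\IC_p$, with $v_p(p)=1$. As $p\nmid\Delta(z_0)$, Hensel's lemma shows that $F(z_0+y,\cdot)$ has $d$ roots $x_1(y),\ldots,x_d(y)\in\Oseen_p[[y]]$. We number them so that $x_1(0)$ reduces to the root that defines $\ppp$. Each of the $N$ embeddings $\M\to\IC_p((y))$ with $z\mapsto z_0+y$ sends $(x,x')$ to a pair $(x_i(y),x_j(y))$ with $i\neq j$. We call these $N$ pairs $\varsigma=(i,j)$ the \emph{sheets} of $Y$. For $z=z_0+Qn$, the $\IC_p$-points of $Y$ above $z$ are obtained by putting $y=Qn$ in the sheets. Define
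$$v_\varsigma=\begin{cases}\ell&\text{if }i=1,\\-\ell&\text{if }j=1,\\0&\text{otherwise.}\end{cases}$$
For every $z\in\W$ and every embedding $\iota:M_z\to\IC_p$, we then have
\begin{equation}\label{eq:valuation}
v_p(\iota\tau_z)=v_\varsigma,\qquad\text{where $\varsigma$ is the sheet of $\iota P_z$.}
\end{equation}
The field $\M$ has degree $N/d$ over both $\IQ(z,x)$ and $\IQ(z,x')$. Hence exactly $N/d$ sheets have $i=1$, and exactly $N/d$ have $j=1$, so that
\begin{equation}\label{eq:meanzero}
\sum_\varsigma v_\varsigma=0.
\end{equation}
The same statements hold at $q$, with $-\ell$ in place of $\ell$.

\subsection{The auxiliary polynomial}
We call a polynomial with integer coefficients \emph{moderate} if its degree in $n$ is $O(\mu)$, its degrees in the other variables are $O(1)$, and its coefficients are at most $\exp((\log H)^{O(1)})$ in absolute value.

\begin{lemma}\label{lem:aux}
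There is a moderate polynomial $\Psi\in\IZ[n,x,x',T]$, with non-zero image in $\M[T]$, such that $\Psi(n,x_z,x_z',\tau_z)=0$ for all $z=z_0+Qn\in\W$.
\end{lemma}

\begin{proof}
Consider the $S=N\mu(J+1)$ polynomials
\begin{equation}\label{eq:columns}
n^aw^b\Delta(z)^{\max\{\nu-j,0\}}(T-1)^j\qquad(0\leq a<\mu,\quad0\leq b<N,\quad0\leq j\leq J).
\end{equation}
Their images in $\M[T]$ are linearly independent over $\IQ$. Form the matrix with one column for each of them and one row for each pair $(z,\sigma)$, where $z\in\W$ and $\sigma:M_z\to\Qbar$ is an embedding. The entries are the values at $(\sigma P_z,\sigma\tau_z)$. Let $\mathcal{D}$ be an $S\times S$ minor. We show that $\mathcal{D}=0$ by estimating it at all places.

\emph{Archimedean places.} We have $\sum_j\max\{\nu-j,0\}\leq J+1$ and $S\ll\log H$. So every complex conjugate of $\mathcal{D}$ has absolute value at most
\begin{equation}\label{eq:arch}
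S^S\,3^{JS}L^{S\mu/2}H^{2A_1S}\leq H^{(2A_1+1/2)S}.
\end{equation}

\emph{Finite places not above $p$ or $q$.} At these places all entries are integral, and by \eqref{eq:congruence} the row $(z,\sigma)$ is divisible by $\sigma(\ddd_z)^\nu$. In the product formula, normalised by the degree of the field, \eqref{eq:gain} shows that these places together contribute at most
\begin{equation}\label{eq:ram}
H^{-\nu\gamma'S}\leq H^{-(2A_1+2)S}.
\end{equation}

\emph{Places above $p$ and $q$.} Fix any embedding $\Qbar\to\IC_p$. Replacing $n^a$ by $y^a=(Qn)^a$ in \eqref{eq:columns} turns $\mathcal{D}$ into $\mathcal{D}'=Q^{S(\mu-1)/2}\mathcal{D}$. A row of $\mathcal{D}'$ that belongs to the sheet $\varsigma$ has the form
$$\sum_{i=0}^J\tau^i\,\mathbf{f}_{\varsigma,i}(Qn).$$
Here $v_p(\tau)=v_\varsigma$ by \eqref{eq:valuation}, and the vectors $\mathbf{f}_{\varsigma,i}\in\Oseen_p[[y]]^S$ do not depend on the row. We expand $\mathcal{D}'$ by multilinearity. Each term assigns to every row one of the $S/\mu$ pairs $(\varsigma,i)$. Suppose that the pair $(\varsigma,i)$ occurs $\mu+r_{\varsigma,i}$ times, so that $\sum r_{\varsigma,i}=0$.

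On expanding the $\mathbf{f}_{\varsigma,i}$ in powers of $y$, we get a non-zero contribution only if rows with the same pair take distinct powers. Since $v_p(Qn)\geq e$, the term has valuation at least
$$\sum_{\varsigma,i}\left(e\binom{\mu+r_{\varsigma,i}}2+(\mu+r_{\varsigma,i})\,i\,v_\varsigma\right)=\frac{eS(\mu-1)}2+\sum_{\varsigma,i}\left(\frac e2r_{\varsigma,i}^2+r_{\varsigma,i}\,i\,v_\varsigma\right),$$
where we have used \eqref{eq:meanzero}. The first summand on the right is $v_p(Q^{S(\mu-1)/2})$. Completing the square shows that each term of the last sum is at least $-J^2\ell^2/(2e)$. Therefore
$$v_p(\mathcal{D})\geq-\frac{SJ^2\ell^2}{2e\mu}.$$
With $p\leq H^\theta$ and \eqref{eq:sizes}, this gives
\begin{equation}\label{eq:padic}
|\mathcal{D}|_p\leq H^{4J^2(\ell\theta)^2S/\mu}\leq H^{S/2}.
\end{equation}
The same bound holds at every place above $q$.

The product of \eqref{eq:arch}, \eqref{eq:ram} and the two bounds \eqref{eq:padic} is $H^{-S/2}<1$. By the product formula, $\mathcal{D}=0$. So our matrix has rank less than $S$.

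It remains to find a small rational vector in the kernel. For each $z$, multiply the values of \eqref{eq:columns} at $(P_z,\tau_z)$ by $(pq)^{\ell J}x_z^i{x_z'}^j$ and take the trace from $M_z$ to $\IQ$, for all $0\leq i,j<d$. The resulting rows have the same span as the rows $(z,\sigma)$, and their entries are integers of size $H^{O(u)}$. Cramer's rule gives a non-zero integer vector of size $H^{O(uS)}$ in the kernel. We let $\Psi$ be the corresponding combination of the polynomials \eqref{eq:columns}.
\end{proof}

\subsection{Points on the auxiliary curve}
We now prove \eqref{eq:goal}. We call a set of values of $n$ \emph{negligible} if it has $O(L^{1-c})$ elements for some $c=c(A)>0$.

The norm from $\M[T]$ to $\IQ(n)[T]$ of a moderate polynomial is moderate. Indeed, it lies in $\IZ[n,T]$ because $x$ and $x'$ are integral over $\IZ[n]$. The bounds for its degree and its coefficients follow from Cauchy's estimates, since for complex $n$ the roots of $F(z_0+Qn,\cdot)$ are at most $(H+|n|)^{O(1)}$. By Gelfond's inequality \cite[Lemma 1.6.11]{BG}, the factors in $\IZ[n,T]$ of a non-zero moderate polynomial are moderate too. If $\Theta\in\IZ[n,T]$ is moderate, irreducible and of positive degree in $T$, then Lemma \ref{lem:HIT} and \eqref{eq:sizes} show that $\Theta(n,T)$ stays irreducible of the same degree outside a negligible set of $n$.

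We apply this first to the minimal polynomial of $w$. After discarding a negligible set, we may assume that $[M_z:\IQ]=N$. Thus all $N$ points of $Y$ above $z$ are conjugates of $P_z$.

In $\M[T]$ we factor $\Psi=\psi\Psi_1\cdots\Psi_g$, with $\psi\in\M^\times$ and the $\Psi_i$ monic and irreducible. The leading coefficient $\psi$ vanishes above $O(\mu)$ values of $n$, which we discard. At all other points of $Y$ the coefficients of the $\Psi_i$ are regular, because $Y$ is normal. As $g\leq J$, we may assume that for all remaining $z$ the number $\tau_z$ is a root of the specialisation of $\Psi_1$ at $P_z$. Let $\Phi$ be a root of $\Psi_1$ in an algebraic closure of $\M$. We may suppose that $\Phi\neq0$, as $\tau_z\neq0$. There are three cases.

\emph{Case 1: $\Phi\notin\M$.} Choose an integer $\lambda'\ll1$ such that $\Phi+\lambda'w$ generates $\M(\Phi)$ over $\IQ(n)$. Its minimal polynomial $\Theta\in\IZ[n,T]$ divides the norm of $\Psi(T-\lambda'w)$, so it is moderate. It has degree at least $2N$ in $T$. But $\Theta(n,T)$ has the root $\tau_z+\lambda'w_z\in M_z$, whose degree is at most $N$. Hence $n$ lies in a negligible set.

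In the other two cases $\Phi\in\M$, and $\tau_z=\Phi(P_z)$. The minimal polynomial
$$\Theta=f_0(n)T^h+\cdots+f_h(n)\in\IZ[n,T]$$
of $\Phi$ divides the norm of $\Psi$, so it is moderate.

\emph{Case 2: $\Phi\in\M$, and $f_0f_h$ is not constant.} The polynomials $f_0,\ldots,f_h$ have no common root. By Cramer's rule, the ideal that they generate in $\IZ[n]$ contains an integer $R$ with $1\leq R\leq\exp((\log H)^{O(1)})$. Outside a negligible set, $\Theta(n,T)$ is irreducible of degree $h$. It is then the minimal polynomial of $\tau_z$ over $\IZ$, multiplied by a divisor of $R$. As $\tau_z$ is a unit away from $pq$, every prime factor of $f_0(n)f_h(n)$ divides $pqR$.

There are at most $P=(\log H)^C$ such primes, for some $C=C(A)\geq1$. We apply Lemma \ref{lem:Sunit} with $f=f_0f_h$, $\delta\ll\mu$ and $\eta=1/(4C)$. By \eqref{eq:sizes} we have $\delta P^\eta\ll(\log H)^{1/2}=o(\log L)$. So there are $O(L^{1-\eta/4})$ possibilities for $n$, which is negligible.

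\emph{Case 3: $\Phi\in\M$, and $f_0f_h$ is constant.} Now $\Phi$ and $1/\Phi$ are integral over $\IQ[z]$, so $\Phi$ is a unit on $Y$. We show that no $z$ remains in this case.

Let $B=\IZ_{(p)}[z,1/\Delta]$ and $\mathcal{X}=\Spec B[x]/(F)$, which is finite and \'etale over $B$. Let $\mathcal{Y}$ be the connected component of $\mathcal{X}\times_B\mathcal{X}$ with generic fibre $Y$. It is smooth over $\IZ_{(p)}$. So it is regular, and its special fibre is a disjoint union of reduced irreducible curves $C$. The divisor of $\Phi$ on $\mathcal{Y}$ has the form $\sum_Cm_CC$. Hence $v_p(\Phi(P))=m_C$ for every $\Oseen_p$-point $P$ that reduces to a point of $C$.

Suppose that some $z$ remains. Since $p\nmid\Delta(z)$, the $N$ points of $Y(\IC_p)$ above $z$ are $\Oseen_p$-points of $\mathcal{Y}$, and they reduce bijectively to the geometric points of the special fibre above $z$. They are all conjugate to $P_z$. So by \eqref{eq:valuation}, the value of $\Phi$ at the point on the sheet $\varsigma$ has valuation $v_\varsigma$.

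Take a sheet of the form $(1,j)$, and let $C$ be the curve to which its point reduces. Then $m_C=\ell$. The second projection $C\to\mathcal{X}_{\IF_p}$ is finite and \'etale. Its target is irreducible, because $p$ is suitable, so it is surjective. Therefore $C$ also contains the reduction of the point on some sheet $(i,1)$. This gives $m_C=-\ell$, a contradiction.

We have proved \eqref{eq:goal}. Summing over the $O(H/L)$ sets $\W$ yields $\#S_\ell(p,q)\ll H^{1-c/(2\mu)}$. As $\mu\ll u^2$, Proposition \ref{prop:count} follows. \qed

\section{Bounding the number of bad fields}\label{sec:bad}

\begin{lemma}\label{lem:smalldisc}
There are $O(H^{4/5})$ values $z\in S_F(H)$ with $D_{K_z}<H^\gamma$.
\end{lemma}

\begin{proof}
Schmidt \cite{Sch2} showed that there are $O_d(X^{(d+2)/4})$ fields of degree $d$ with $D_K\leq X$. So there are $O(H^{1/4})$ fields $K$ to consider. Fix one of them. By Minkowski's second theorem it has an integral generator $\beta$ all of whose conjugates are $O(D_K^{1/2})$.

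As $F$ is irreducible over $K$, the algebra $K(z)[x]/(F)$ is a field of degree $d^2$ over $\IQ(z)$. It is generated by $x+\lambda\beta$ for some integer $\lambda\ll1$. Thus $\Theta(z,T)=N_{K/\IQ}F(z,T-\lambda\beta)$ is irreducible, and its coefficients are $H^{O(1)}$. If $K_z\cong K$, then $\Theta(z,T)$ has a root of degree at most $d$. By Lemma \ref{lem:HIT} this happens for $O(H^{1/2}(\log H)^{O(1)})$ integers $|z|\leq H$.
\end{proof}

\begin{lemma}\label{lem:bad}
Let $m\in\IN$ and $(\log H)^3\leq Z\leq H^{1/(3m)}$, and put $M=Z/(24A\log Z)$. Then
$$\#\B(Z,M)\ll_mH^{4/5}+HZ^{-m}(\log Z)^{2m}.$$
\end{lemma}

\begin{proof}
By Ostrowski's theorem in the form \cite[Chapter V, \S2]{Sch1}, $F$ remains absolutely irreducible modulo every prime that does not divide a certain positive integer of size $H^{O(1)}$. This excludes $O(\log H)$ primes. Let $\mathscr{P}$ be the set of the remaining primes in $(Z/2,Z]$, so that $\#\mathscr{P}\geq Z/(4\log Z)$.

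For $p\in\mathscr{P}$, let $\Omega_p$ be the set of $z\in\IF_p$ such that $\Delta(z)\neq0$ and $F(z,\cdot)$ has a root in $\IF_p$. By Weil's bound the curve $F=0$ has at least $p/2$ points over $\IF_p$. Also $\Delta$ is not identically zero modulo $p$, since $p>d$. Hence $\delta_p=\#\Omega_p/p\geq1/(3A)$. The prime $p$ is suitable for each $z\in S_F(H)$ that reduces into $\Omega_p$. Put
$$E(z)=\sum_{p\in\mathscr{P}}\left(1_{\Omega_p}(z)-\delta_p\right).$$
If at most $M$ primes $p\leq Z$ are suitable for $z$, then $|E(z)|\geq M$.

We expand $E(z)^{2m}$ and sum over $|z|\leq H$. Each of the at most $Z^{2m}$ terms is periodic with period at most $Z^{2m}$. By the Chinese remainder theorem, its mean is zero unless every prime in it occurs at least twice. Thus
$$\sum_{|z|\leq H}E(z)^{2m}\ll_mHZ^m+Z^{4m}\ll HZ^m.$$
Markov's inequality and Lemma \ref{lem:smalldisc} complete the proof.
\end{proof}

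\section{Proofs of theorems}\label{sec:proofs}

Let $F$ be $(A,H)$-admissible. Suppose that $m\in\IN$, $\theta\leq1/(4m)$, $Z=H^\theta\geq(\log H)^3$ and $u=\max\{1,\ell\theta\}\leq(\log H)^{1/8}$. By Propositions \ref{prop:framework} and \ref{prop:count} and Lemma \ref{lem:bad}, we have $I_\ell(K_z)\gg_A Z/\log Z$ for all $z\in S_F(H)$ with at most
\begin{equation}\label{eq:master}
O_{A,m}\left(H^{4/5}+H^{1-m\theta}(\log H)^{2m}+H^{1+2\theta-c_0/u^2}\right)
\end{equation}
exceptions.

\subsection{Proof of Theorem \ref{thm:pencil}}
We may assume that $H$ is large. Put
$$\kappa=\min\{1,k/\ell\}^{2/3},\qquad c_1=\min\{c_0/3,1/8\},\qquad\theta=\frac{c_1}{\ell\kappa^{1/2}},\qquad m=\lceil\min\{k,\ell\}\rceil.$$
Then $\min\{k,\ell\}\,\theta=c_1\kappa$. Hence $\theta\leq c_1\kappa\leq k\theta$ and $c_1\kappa\leq m\theta\leq1/4$. Moreover $u\leq\kappa^{-1/2}\leq\ell^{1/3}\leq(\log H)^{1/8}$ and $Z\geq H^{c_1/\ell}\geq(\log H)^3$. So \eqref{eq:master} applies. As $2\theta-c_0/u^2\leq-c_1\kappa$, there are $O_{A,k}(H^{1-c_1\kappa}(\log H)^{2m})$ exceptions.

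By \eqref{eq:I}, each exception contributes at most $(\log H)^{O_A(k)}$ to the sum. Every other $z$ contributes at most $Z^{-k}(\log H)^{O_A(k)}$. The sum is therefore
$$\ll_{A,k}H^{1-c_1\kappa}(\log H)^{O_A(k)}.$$
Since $\kappa\geq(\log H)^{-1/4}$, the theorem follows with $c=c_1/2$.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:lines}
Let $a(\vt)$ be the leading coefficient of $F$ in $x$. Replacing $F$ by $a^{d-1}F(\vt,x/a)$ does not change the fields $K_\vt$, so we may assume that $F$ is monic in $x$. The case $s=1$ is then contained in Theorem \ref{thm:pencil}.

Let $s\geq2$. The hypersurface $F=0$ is irreducible over $\Qbar$ and dominates the space of parameters. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}, the preimage of a general line is irreducible over $\Qbar$. We choose a rational direction in which the general line has this property. After a change of variables in $\mathrm{GL}_s(\IZ)$, which enlarges $H$ by a constant factor, we may assume that this is the direction of the last coordinate.

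There is then a non-zero polynomial $G\in\IZ[t_1,\ldots,t_{s-1}]$ such that $F(\vt',z,x)$ is irreducible over $\Qbar$ whenever $G(\vt')\neq0$. For integral $\vt'\in[-H,H]^{s-1}$ with $G(\vt')\neq0$, this polynomial is $(A,H)$-admissible, with $A$ depending only on $F$. We sum the bound of Theorem \ref{thm:pencil} over these $\vt'$. There remain $O_F(H^{s-1})$ points $\vt$ with $G(\vt')=0$, and for these we use \eqref{eq:landau}.

\subsection{Proof of Corollary \ref{cor:almostall}}
Let $c$ be as in Theorem \ref{thm:main}, and take $k=1$. By Markov's inequality,
$$\#\Cl_{K_\vt}[\ell]\leq D_{K_\vt}^{1/2}H^{-c\ell^{-2/3}/2}$$
holds with $O_F(H^{s-c\ell^{-2/3}/2})$ exceptions. Since $\log D_{K_\vt}\ll_F\log H$, the claim follows after decreasing $c$.

\subsection{Proof of Theorem \ref{thm:exponent}}
As in \S\ref{sec:lines}, it is enough to bound the number of exceptions by $o(H)$, uniformly for $(A,H)$-admissible $F$. We take $m=1$ and $\theta=(\log H)^{\varepsilon-1}$, so that $Z=\exp((\log H)^\varepsilon)$. For every $\ell\leq(\log H)^{9/8-\varepsilon}$ we have $u\leq(\log H)^{1/8}$, and the sum of \eqref{eq:master} over these $\ell$ is $o(H)$. If $z$ lies in none of the exceptional sets, and the exponent of $\Cl_{K_z}$ is one of these $\ell$, then $R_{K_z}=I_\ell(K_z)\gg_A Z/\log Z$.

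\section{Cyclic extensions of prime degree}\label{sec:cyclic}

It remains to prove Theorem \ref{thm:cyclic}. We may assume that $X$ is large in terms of $d$ and $\ell$. For $d=2$ we apply Theorem \ref{thm:pencil} with $F=x^2-z$ and $H=X$.

Let $d$ be odd. Let $\zeta$ be a primitive $d$-th root of unity, and let $\sigma_b$ be the automorphism $\zeta\mapsto\zeta^b$ of $\IQ(\zeta)$. Let $V$ be the group of classes $\alpha\in\IQ(\zeta)^\times/\IQ(\zeta)^{\times d}$ that satisfy $\sigma_b(\alpha)=\alpha^b$ for all $b$. By Kummer theory, each non-trivial $\alpha\in V$ determines a cyclic field $K$ of degree $d$ with $K(\zeta)=\IQ(\zeta,\alpha^{1/d})$, and every such field arises in this way. Put $\vartheta=\sum_{a=1}^{d-1}a\sigma_a^{-1}$. Then $\sigma_b\vartheta\equiv b\vartheta\pmod d$, so the class of $\pi^\vartheta$ lies in $V$ for every $\pi\in\IQ(\zeta)^\times$.

\begin{lemma}\label{lem:param}
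There is a finite set $\mathscr{A}\subset\IZ[\zeta]$ of representatives of classes in $V$ with the following property. Every cyclic field of degree $d$ with $D_K\leq X$ arises from $\alpha_0\pi^\vartheta$ for some $\alpha_0\in\mathscr{A}$ and some $\pi\in\IZ[\zeta]$ all of whose conjugates are $O_d(X^{1/(d-1)^2})$.
\end{lemma}

\begin{proof}
Let $K$ arise from $\alpha$. For every prime ideal $\qqq$ we have $v_{\sigma_a^{-1}\qqq}(\alpha)\equiv a\,v_\qqq(\alpha)\pmod d$. So a prime $q\neq d$ that ramifies in $K$ splits completely in $\IQ(\zeta)$, and exactly one $\qqq\mid q$ has $v_\qqq(\alpha)\equiv1\pmod d$. Let $\mathfrak{m}$ be the product of these $\qqq$. Then $N(\mathfrak{m})\leq X^{1/(d-1)}$, and away from $d$ the ideals $(\alpha)$ and $\mathfrak{m}^\vartheta$ agree up to $d$-th powers.

Choose an integral ideal $\mathfrak{b}$ from a fixed set of representatives of the class group such that $\mathfrak{m}\mathfrak{b}=(\pi)$ is principal. After multiplying $\pi$ by a unit, all its conjugates are $O_d(N(\mathfrak{m})^{1/(d-1)})$. The valuations of $\alpha\pi^{-\vartheta}$ are divisible by $d$ outside a fixed finite set of primes. Hence its class lies in a finite subset of $V$.
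\end{proof}

We write $\pi=\pi_0+z$ with $z\in\IZ$ and $\pi_0\in\IZ\zeta+\cdots+\IZ\zeta^{d-2}$. All coordinates are at most $H$, for some $H\asymp_dX^{1/(d-1)^2}$. There are $O_d(H^{d-2})$ choices of $\pi_0$. Of these, $O_d(H^{d-3})$ do not generate $\IQ(\zeta)$. They account for $O_d(H^{d-2})$ fields, whose contribution is acceptable by \eqref{eq:landau}.

Fix $\alpha_0\in\mathscr{A}$ and one of the other $\pi_0$. We treat $z$ as a variable and put
$$\Pi(z)=\alpha_0\prod_{a=1}^{d-1}\left(\sigma_a^{-1}(\pi_0)+z\right)^a.$$
This polynomial has a simple zero, so it is not a $d$-th power in $\Qbar(z)$. Let $y^d=\Pi(z)$. Since $\sigma_b(\Pi)/\Pi^b$ is a $d$-th power, $\IQ(\zeta,z,y)$ is abelian over $\IQ(z)$, with group $\IZ/d\IZ\times(\IZ/d\IZ)^\times$. Let $y_1,\ldots,y_{d-1}$ be the images of $y$ under the second factor. Then $y_b^d=\sigma_b(\Pi)(z)$ and $y_b\in y^b\,\IQ(\zeta,z)^\times$.

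Hence $x=y_1+\cdots+y_{d-1}$ is integral over $\IZ[z]$ and generates the subfield of degree $d$ over $\IQ(z)$. It also has degree $d$ over $\Qbar(z)$. Its minimal polynomial $F\in\IZ[z,x]$ is therefore irreducible over $\Qbar$. For complex $z$, the roots of $F(z,\cdot)$ are $O_d((H+|z|)^{(d-1)/2})$. By Cauchy's estimates, $F$ is $(A,H)$-admissible with $A$ depending only on $d$.

If $z$ is an integer and $\Pi(z)$ is not a $d$-th power in $\IQ(\zeta)$, then the construction specialises. It shows that $z\in S_F(H)$ for $|z|\leq H$, and that $K_z$ is the cyclic field that arises from $\Pi(z)=\alpha_0\pi^\vartheta$. We apply Theorem \ref{thm:pencil} to $F$ and sum over $\alpha_0$ and $\pi_0$. After decreasing $c$ if necessary, we obtain
$$\sum_K\#\Cl_K[\ell]^k\ll_{d,\ell,k}X^{k/2}H^{d-1-c\min\{1,\,k/\ell\}^{2/3}}.$$
As $H^{d-1}\asymp_dX^{1/(d-1)}$, this proves Theorem \ref{thm:cyclic}.

\end{document}
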